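\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Semismall Collapsing Maps and Vanishing Polyhedra\\ for Arbitrary Holomorphic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a holomorphic function on a Whitney stratified complex analytic set. We construct a subanalytic flow carrying the fibers of $f$ radially into $f^{-1}(0)$, whose descending sets obey the half-dimension bounds that Goresky and MacPherson proposed for Morse critical points. Nothing is assumed about the singularities of $f$. The resulting map from the nearby fiber to the special fiber is stratified semismall, and direct image along it is the nearby cycle functor. This extends the vanishing polyhedra of Thom and L\^e from isolated singularities to all singularities. The main point is that the fibers of a collapsing map can be prescribed independently over the different strata.
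\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main Results}

Goresky and MacPherson conjectured that, in complex stratified Morse theory, the trajectories running into a critical point can be made to fill at most half the dimension of each stratum \cite[Part II, \S 6.6]{GM2}. Versions of this were proved by Grinberg \cite{Gr2}, \cite{Gr3}; see also Cho and Marelli \cite{CM}. Here we study the corresponding question for a holomorphic function with an arbitrary critical locus.

We use the word {\em definable} for ``globally subanalytic.'' When all the data are algebraic, it may be read as ``semialgebraic'' throughout. A {\em space} is a locally compact definable set, partitioned into finitely many labeled definable {\em pieces} (usually its intersections with strata). An {\em isomorphism} is a definable homeomorphism preserving the labels. Subsets of a space, and its products with intervals or Euclidean cones, inherit labels. We put $\dim\emptyset=-\infty$.

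\begin{defn}\label{spine}
A compact subset $K$ of a space $U$ is a spine if there exist a proper continuous definable function $\phi:U\to[0,\infty)$ with zero set $K$, and an isomorphism $U\sm K\cong\phi^{-1}(1)\times(0,\infty)$ carrying $\phi$ to the second projection.
\end{defn}

Let $M$ be a complex manifold, let $\Delta\subset\C$ be a disc around $0$, let $X\subset M\times\Delta$ be a closed analytic subset, and let $f:X\to\Delta$ be the projection. Let $\cS$ be any complex analytic Whitney stratification of $X$, with connected strata, such that $f^{-1}(0)$ is a union of strata. We write $A$ for strata in $f^{-1}(0)$ and $B$ for the others. Fix a compact domain $\Omega\subset M$ whose boundary, possibly empty, is a real analytic hypersurface transverse to the strata $A$. Put
$$X_t=X\cap(\Omega\times\{t\}).$$
This setting includes every projective family over a disc. By taking the graph, and a small ball $\Omega$, it also includes every holomorphic function germ on a singular analytic set.

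\begin{defn}\label{collapse}
Let $\eps>0$, $T=\bigcup_{|t|\le\eps}X_t$, and $L=\bigcup_{|t|=\eps}X_t$. A collapse of $f$ is a continuous definable map $\Phi:L\times[0,1]\to T$ such that:

(a) $\Phi(x,1)=x$ and $f(\Phi(x,u))=u\,f(x)$;

(b) $\Phi$ restricts to an isomorphism $L\times(0,1]\to T\sm X_0$.

\noindent
For $|t|=\eps$, the collapsing map $r_t:X_t\to X_0$ is given by $r_t(x)=\Phi(x,0)$.
\end{defn}

\begin{thm}\label{main}
For all small $\eps>0$ there is a collapse of $f$ such that, for all $|t|=\eps$, all strata $A,B$, and all $z\in A\cap X_0$, we have
$$\dim_\R\, r_t^{-1}(z)\cap B\;\le\;\dim_\C B-\dim_\C A-1.$$
\end{thm}

The set $B\cap X_t$ has complex dimension $\dim_\C B-1$, so the inequality says exactly that $r_t$ is stratified semismall. Equivalently, the descending set $\Phi(r_t^{-1}(z)\times[0,1])$ of $z$ along the ray through $t$ meets $B$ in real dimension at most $\dim_\C B-\dim_\C A$. This set is compact and subanalytic, hence triangulable and Whitney stratifiable. When $z$ is a point stratum and $\mathrm{Re}\,f$ is a Morse function for some coarser stratification, the two real rays give the bounds of \cite{GM2}, \cite{Gr3}. Our flow is not the flow of a controlled vector field, however, so we do not claim the conjecture of \cite{GM2} in its literal form.

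Theorem \ref{main} is the combination of the next two results. By a {\em Milnor fiber} at $z$ we mean the open one, $\{|x-z|<\delta,\ f(x)=t\}$ with $0<t\ll\delta\ll1$. Let $F_A$ be the Milnor fiber of $f$ on a complex normal slice to $A$. Its isomorphism class depends only on $A$ (Section 4.4).

\begin{thm}\label{realize}
Choose any spine $K_A$ of $F_A$ for each $A$. For all small $\eps>0$ there is a collapse of $f$ with $r_t^{-1}(z)\cong K_A$ for all $|t|=\eps$, all $A$, and all $z\in A\cap X_0$.
\end{thm}

\begin{thm}\label{milnor}
Let $(V,0)$ be a complex analytic germ, partitioned into finitely many analytically constructible pieces, and let $f:(V,0)\to(\C,0)$ be holomorphic. The Milnor fiber of $f$ has a spine $K$ with $\dim_\R K\cap B\le\dim_\C B-1$ for every piece $B$.
\end{thm}

Theorem \ref{realize} asks for no compatibility between the different $K_A$, or between $K_A$ and any monodromy. The following proposition, which expresses the usual properties of a specialization map, shows that the fibers of a collapse are always spines.

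\begin{prop}\label{nearby}
For every collapse of $f$, the following hold over the interior of $\Omega$.

(i) The preimage under $r_t$ of a small open ball around $z\in X_0$ is isomorphic to the Milnor fiber at $z$, and $r_t^{-1}(z)$ is a spine of it.

(ii) For every bounded $\cS$-constructible complex $P$, the nearby cycles are given by $\psi_fP\cong Rr_{t*}(P|_{X_t})$.
\end{prop}

\begin{cor}\label{thomle}
Suppose that $\cS$ refines a complex analytic Whitney stratification $\cS_0$ and agrees with it off $f^{-1}(0)$. (Every $\cS_0$ has such a refinement.) Let $\Sigma\subset X_0$ be the set of critical points of $f$ relative to $\cS_0$. Then in Theorem \ref{main} we can require every $r_t$ to be a homeomorphism over $X_0\sm\Sigma$. The vanishing polyhedron $r_t^{-1}(\Sigma)$ has real dimension at most $\dim_\C X_t+\dim_\C\Sigma$.
\end{cor}

For an isolated singularity, the existence of a vanishing polyhedron and a continuous collapsing map was conjectured by Thom (for smooth $X$). A proof was sketched by L\^e \cite{Le2} and completed by L\^e and Menegon Neto \cite{LM}. That construction takes place over a path or a sector in the disc. Menegon Neto \cite{Me} treated functions on $\C^{n+1}$ whose critical locus is a smooth curve. In general his map is a homeomorphism only off a polyhedron of real dimension $n+1$ in $X_0$, and he regarded a natural extension to arbitrary critical loci as unlikely. For plane curves, Portilla Cuadrado and Sigur{\dj}sson \cite{PS} obtained spines at all angles simultaneously, from a metric gradient. Specialization maps for arbitrary $f$ have long been available \cite[\S 6]{GM1}, but without the dimension bounds; for normal crossings they go back to Clemens \cite{Cl}.

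Our results also give a geometric form of Artin's theorem on affine morphisms.

\begin{cor}\label{affine}
Let $U$ be a complex algebraic variety with an algebraic stratification $\{B\}$.

(i) If $U$ is affine, it has a semialgebraic spine $K$ with $\dim_\R K\cap B\le\dim_\C B$ for all $B$. There is a deformation retraction of $U$ onto $K$ which keeps each point in its stratum until the final instant.

(ii) Let $g:U\to Z$ be an affine morphism to a projective variety. There exist a compact semialgebraic $K\subset U$, a continuous semialgebraic $r:K\to Z$, and an algebraic stratification $\{A\}$ of $Z$, such that
$$\dim_\R r^{-1}(z)\cap B\le\dim_\C B-\dim_\C A\qquad(z\in A),$$
and $Rg_*P\cong Rr_*(P|_K)$ for every bounded complex $P$ constructible with respect to $\{B\}$.
\end{cor}

Part (i) concerns the question raised in \cite[Part II, \S $1.1^*$]{GM2} and again in \cite[\S 1.3]{Gr3}. Half-dimensional subanalytic retracts of Stein spaces are due to Hamm and Mihalache \cite{HM}; we include (i) for the sake of the stratified product structure on $U\sm K$. Other relative versions of their theorem appear in \cite{Ke}.

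\subsection{Possible Refinements}

Three natural strengthenings of Theorem \ref{main} are false.

First, the bound cannot be lowered. At an isolated hypersurface singularity the Milnor fiber has middle-dimensional homology, so the bound is attained, by Proposition \ref{nearby}.

Second, $r_t$ cannot in general be simplicial. Let $X_t$ have pure complex dimension $n$. A simplicial map on $X_t$ with an infinite fiber is degenerate on some top simplex, so its infinite fibers fill an open set. But the infinite fibers of a semismall map fill a set of real dimension less than $2n$.

Third, although the fibers over a stratum are isomorphic, they need not form a fiber bundle. Take $f=w\,h(x,y)$, where $h=(x^2+y^3)(x^3+y^2)$, and take $A=\{x=y=0,\ w\ne0\}$. The fibers over $A$ are finite graphs, and a homeomorphism of a finite graph has finite order on $H^1$. By Proposition \ref{nearby}, the monodromy of $H^1$ around $A$ is, up to inversion, the monodromy of $h$. This has infinite order \cite{AC}.

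We leave open whether Theorem \ref{main} extends to Thom maps with a base of higher dimension, simultaneously for all fibers, including those over the discriminant.

\subsection{Some Motivation}

The perversity of nearby cycles (see \cite{GM1}, \cite{KS}) becomes a dimension count. If $P$ is perverse on $X_t$ and constructible for the induced stratification, Theorem \ref{main} gives $H^i(r_t^{-1}(z);P)=0$ for $z\in A$ and $i>-\dim_\C A$. This is the support condition for $Rr_{t*}P$. The cosupport condition follows by duality, since $r_t$ is proper. The same count applies to the Springer resolution. In \cite{Gr1}, nearby cycles serve as a substitute for that resolution where none is available. Theorem \ref{main} shows that a semismall map is always available if it is allowed to be subanalytic.

Semismallness also lets one pull back half-dimensional sets. If a definable $C\subset X_0$ satisfies $\dim_\R C\cap A\le\dim_\C A$ for all $A$, then $\dim_\R r_t^{-1}(C)\cap B\le\dim_\C B-1$ for all $B$. For example, let $X_0$ be a projective toric variety with moment map $\mu$. The fibers of $\mu$ are totally real tori. Hence all fibers of $\mu\circ r_t$ are polyhedra of dimension at most $\dim_\C X_t$. This is a subanalytic counterpart of the maps constructed symplectically in \cite{HK}.

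\subsection{Contents of this Paper}

Section 2 lists the results we quote and proves some lemmas on links and spines. Section 3 describes the normal crossing case, and uses it to explain the construction. Section 4 contains the proofs. Its central step, Proposition \ref{prescribe}, is a statement of real geometry. It is used both for the final collapse and in the induction which produces the spines.

\section{Technical Preliminaries}

\subsection{Triangulations and Isotopy Lemmas}

We embed all manifolds real analytically in Euclidean space. We freely use curve selection, the \L ojasiewicz inequality, definable Whitney stratifications, and Hardt's theorem \cite{DM}. The latter says that a continuous definable map on a space is trivial, compatibly with the pieces, over each member of some finite definable partition of the target. Applied to a proper function, it shows that every space has a spine.

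\begin{thm}[{\cite{Sh1}; see also \cite[Theorems 2.1, 2.2]{Sh2}}]\label{tri}
(i) Given a continuous definable function on a compact space, there is a definable triangulation in which the function is affine on simplices and the pieces are unions of open simplices.

(ii) Two compact polyhedra, each with a finite family of subpolyhedra, which are definably homeomorphic as such, are PL homeomorphic as such.
\end{thm}

\begin{thm}[{\cite[\S II.6]{Sh1}}]\label{isotopy}
Let $Y$ be a locally closed definable set with a finite definable Whitney stratification. Let $p:Y\to\R^m$ be the restriction of a smooth definable map. Assume that $p$ is proper and submersive on each stratum.

(i) There is a definable stratum preserving trivialization $Y\cong p^{-1}(0)\times\R^m$.

(ii) Suppose $p=p'\circ q$, where $p':Y'\to\R^m$ satisfies the same assumptions and $q:Y\to Y'$ is a proper definable Thom map. (That is, $q$ is smooth, maps strata submersively to strata, and satisfies Thom's condition $a_q$.) Then $p$ and $p'$ can be definably trivialized so that $q$ becomes a product map $q_0\times\mathrm{id}$.
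\end{thm}

In (i) one can replace $\R^m$ by an open ball. Cutting with a small ball in the source, one also sees that a stratified submersion is definably trivial near any point, with no properness assumption. We normalize such local trivializations to be the identity on the central fiber.

\begin{thm}[{\cite[Theorem 4.3.2]{BMM}; see also \cite{Pa}}]\label{wf}
Let $f$ be holomorphic on a complex analytic set with a complex analytic Whitney stratification, in which $f^{-1}(0)$ is a union of strata. Then condition $w_f$ holds. That is, near each point of a stratum $A\subset f^{-1}(0)$, for $y\in A$ and $x$ in a stratum $B\not\subset f^{-1}(0)$, the unit vectors of $T_yA$ lie within $O(|x-y|)$ of $\ker d_x(f|_B)$. In particular, $a_f$ holds.
\end{thm}

Condition $a_f$ gives the Milnor--L\^e fibration \cite{Le1}: on a small closed ball of radius $\delta$, the function $f$ is a proper stratified submersion over a punctured disc $0<|t|<\eta(\delta)$. By the \L ojasiewicz inequality, we may take $\eta(\delta)$ to be a power of $\delta$.

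\subsection{Spines and Open Links}

The first lemma is Durfee's uniqueness argument for neighborhoods \cite{Du}, in stratified form.

\begin{lemma}\label{durfee}
Let $\phi_0,\phi_1\ge0$ be continuous definable functions on a compact space $W$, with the same zero set. For small $\delta>0$, the isomorphism class of the pair $(\{\phi_i\ge\delta\},\{\phi_i=\delta\})$ is independent of $i$ and $\delta$.
\end{lemma}

\begin{pf}
Independence of $\delta$ follows from Hardt's theorem. Pass to the graph of $(\phi_0,\phi_1)$, and choose a Whitney stratification compatible with the pieces and the zero set. The functions $\phi_\lambda=(1-\lambda)\phi_0+\lambda\phi_1$, for $\lambda\in[0,1]$, have no stratified critical values in some fixed interval $(0,\delta_0)$. Otherwise curve selection gives an arc $x(\tau)$, lying in one stratum off the zero set and tending to the zero set, with $x(\tau)$ critical for some $\phi_{\lambda(\tau)}$. Both functions $\phi_i(x(\tau))$ are positive and tend to $0$, so both have positive derivative for small $\tau>0$. Then $d\phi_{\lambda(\tau)}(x'(\tau))>0$, a contradiction.

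Now put $\lambda(v)=v^2/(v^2+(1-v)^2)$, and apply Theorem \ref{isotopy} to the projection of $\{(x,v)\in W\times\R\mid\phi_{\lambda(v)}(x)\ge\delta\}$ to $\R$.
\end{pf}

Let $K$ and $\phi$ be as in Definition \ref{spine}. For $c>0$, take the homeomorphism $[0,1]\to[0,c]$ which is the identity on $[0,\frac12\min(c,1)]$ and affine on the rest. Applying it to the coordinate $\phi$ gives an isomorphism
$$m_c:\{\phi\le1\}\to\{\phi\le c\},$$
equal to the identity near $K$. It depends continuously and definably on $c$, and $m_1=\mathrm{id}$. Let $C$ be a Euclidean space or closed half-space, and put $Q=\{(x,v)\in U\times C\mid\max(\phi(x),|v|)=1\}$. Then
\begin{equation}\label{polar}
Q\times(0,\infty)\to(U\times C)\sm(K\times\{0\}),\qquad(x,v;c)\mapsto(m_c(x),cv),
\end{equation}
is an isomorphism. Indeed, $c$ is recovered as the value of $\max(\phi,|\cdot|)$ at the image point.

\begin{lemma}\label{ends}
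Let $K$ be a spine of $U$.

(i) $K\times\{0\}$ is a spine of $U\times C$.

(ii) Let $s:U\to(0,\infty)$ be continuous and definable, and tend to $0$ at infinity. Then $(\{s\ge\eps\},\{s=\eps\})\cong(\{\phi\le1\},\{\phi=1\})$ for small $\eps>0$.
\end{lemma}

\begin{pf}
Part (i) follows from (\ref{polar}). For (ii), apply Lemma \ref{durfee} to $s$ and $1/(1+\phi)$ on the one-point compactification of $U$, and then use $m_c$.
\end{pf}

Let $Y$ be a compact space, let $Z$ be a closed union of pieces, and let $z\in Z$. Choose a continuous definable $\rho\ge0$ vanishing only at $z$. The {\em open link} of $(Y,Z)$ at $z$ is $\{\rho=\delta\}\sm Z$, for small $\delta>0$. By Lemma \ref{durfee}, its isomorphism class depends only on that of the germ at $z$.

\begin{lemma}\label{tube}
Let $s\ge0$ be continuous and definable, with zero set $Z$. There is an integer $k$ such that the open link is isomorphic to $\{\rho<\delta,\ s=t\}$ for all small $\delta$ and all $0<t\le\delta^k$.
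\end{lemma}

\begin{pf}
By Hardt's theorem and the \L ojasiewicz inequality, both the map $(\rho,s)$ and the family of spaces $\{\rho<\delta,\ s=t\}$ are trivial over a region $\{0<\delta\le\delta_0,\ 0<t\le\delta^k\}$. Computed with the function $\max(\rho^k,s)$, the open link is
$$\{\rho\le\delta,\ s=\delta^k\}\cup\{\rho=\delta,\ 0<s\le\delta^k\}.$$
By triviality, the second term can be replaced by $\{\delta\le\rho<2\delta,\ s=\delta^k\}$, keeping its intersection with the first term fixed. The result is $\{\rho<2\delta,\ s=\delta^k\}$.
\end{pf}

In particular, the Milnor fiber of $f$ is the open link of $(f^{-1}[0,\infty),f^{-1}(0))$.

\subsection{Normal Models}

A {\em model} $N$ is a germ of a pair $(Y,Z)$ as above, at a point $o$ such that $\{o\}$ is a piece. We write $F(N)$ for its open link. We say that $(Y,Z)$ has model $N$ along a piece $A\subset Z$ if its germ at every point of $A$ is isomorphic to the germ of $\R^d\times N$ at $(0,o)$, for a fixed $d$. Thus $A$ corresponds to $\R^d\times\{o\}$.

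By triangulating, we represent any germ by a finite union of simplicial cones, with conical pieces. The open link is then the set of rays not lying in $Z$. This gives two simple rules.

(R1) $F(C\times N)\cong C\times F(N)$, for $C$ as above. Indeed, every ray in question meets the product of $C$ with the link of $N$ exactly once.

(R2) Suppose $N=N_0\times[0,\infty)$ and $Z=N_0\times\{0\}$, and the label of $(y,u)$, for $u>0$, depends only on the piece containing $y$. Then $F(N)$ is the cone $N_0\times\{1\}$, and its vertex is a spine.

\begin{lemma}\label{cancel}
Let $N$ be a model, and let $D$ be a germ with $\R^k\times D\cong\R^d\times N$. Then $k\le d$ and $D\cong\R^{d-k}\times N$.
\end{lemma}

\begin{pf}
Isomorphic polyhedral germs are PL isomorphic. To see this, choose compact definable neighborhoods matched by the isomorphism, and retriangulate both polyhedra so that these become subpolyhedra. Apply Theorem \ref{tri}(ii), with the base points marked, to the two retriangulations and to the two neighborhoods.

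So we may assume that the isomorphism is simplicial for some subdivisions, in which the axis $\R^k\times\{o\}$ is a subcomplex. The axis lies in a single piece, so it maps into $\R^d\times\{o\}$. Take a $k$-simplex $\tau$ of the axis with a vertex at the origin, and let $\tau'$ be its image. Projection along the linear span of $\tau$ identifies the cone on the link of $\tau$ with the germ $D$. In the same way, the cone on the link of $\tau'$ is the germ $(\R^d/\mathrm{span}\,\tau')\times N$. The two links are simplicially isomorphic, compatibly with the labels.
\end{pf}

\section{A Model Example}

Let $f=z_1\cdots z_n$ on $\C^n$, stratified by the vanishing of coordinates. We ignore $\Omega$ in this section. The Euclidean gradient flow of $|f|$ preserves the arguments of the $z_i$ and the differences $|z_i|^2-|z_j|^2$. After reparameterization it is given by
$$\Phi(z,u)_i=z_i\sqrt{1-\lambda/|z_i|^2},\qquad\prod_i(|z_i|^2-\lambda)=u^2\prod_i|z_i|^2,$$
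where $0\le\lambda\le\min_i|z_i|^2$. Over a point with exactly $j$ zero coordinates, the fiber of $r_t$ is a torus of dimension $j-1$. This torus is a spine of $F_A\cong(\C^*)^{j-1}$, and the bound of Theorem \ref{main} is an equality.

For $n=2$, the same map can be described without the metric. A closed neighborhood of the node in $X_0$ is a cone on two circles. Over it lies an annulus in $X_t$, and the complement of the core of the annulus is a collar of its boundary. Once $r_t$ is known on the boundary, we send the successive levels of the collar to the successive levels of the cone, and send the core to the vertex.

This recipe makes sense for any spine and any boundary map. Apart from the spine itself, every fiber it produces is a copy of a fiber of the boundary map. We will apply it to each dual cone of a triangulation of $X_0$ in turn. Dual cones and the coning argument (the Alexander trick) are classical tools of PL topology; see in particular \cite{Co}. Our extension uses the levels of a collar instead of a simplicial join, and this is what keeps the fibers from growing.

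\section{Proofs of the Main Results}

\subsection{Prescribing the Fibers}

\begin{prop}\label{prescribe}
Let $Y$ be a compact space, and let $s:Y\to[0,\infty)$ be a continuous definable function whose zero set $Z$ is a union of pieces. Suppose that $(Y,Z)$ has a model $N_A$ along each piece $A\subset Z$, and let $K_A$ be a spine of $F(N_A)$. For small $\eps>0$, put $L=s^{-1}(\eps)$. Then there is a continuous definable map $\Phi:L\times[0,1]\to Y$ such that:

(i) $\Phi(x,1)=x$ and $s(\Phi(x,u))=\eps u$;

(ii) $\Phi$ is an isomorphism of $L\times(0,1]$ onto $s^{-1}(0,\eps]$;

(iii) the fiber of $r=\Phi(\cdot,0)$ over each point of $A$ is isomorphic to $K_A$.
\end{prop}

\begin{pf}
{\em Step 1: the blocks.} Triangulate $Y$ and $s$ as in Theorem \ref{tri}(i). Write $\hat\sigma$ for the barycenter of a simplex $\sigma$. Let $D_\sigma$ be the dual cone, that is, the union of those simplices of the barycentric subdivision whose vertices $\hat\tau$ all satisfy $\tau\ge\sigma$. It is a cone with vertex $\hat\sigma$ and base $\dot D_\sigma=\bigcup_{\tau>\sigma}D_\tau$. The sets $D_\sigma\sm\dot D_\sigma$ partition $Y$.

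Take $\eps$ smaller than all the nonzero numbers $s(\hat\tau)$. Then $s>\eps$ on $D_\tau$ whenever $\tau\not\subset Z$. For $\sigma\subset Z$, put
$$E_\sigma=D_\sigma\cap\{s\le\eps\},\qquad L_\sigma=D_\sigma\cap\{s=\eps\},$$
and let $\partial E_\sigma$, $\partial L_\sigma$ be their intersections with $\dot D_\sigma$. These are the unions of the $E_\tau$, respectively the $L_\tau$, over $\sigma<\tau\subset Z$.

For $y\in D_\sigma$ and $0<c\le1$, write $c\cdot y=(1-c)\hat\sigma+cy$. This point lies in the same open simplex of $Y$ as $y$, and $s(c\cdot y)=c\,s(y)$. Hence $E_\sigma$ is a cone with vertex $\hat\sigma$ and base $L_\sigma\cup\partial E_\sigma$. Also, projection from $\hat\sigma$ gives
\begin{equation}\label{block}
(L_\sigma,\partial L_\sigma)\cong(\dot D_\sigma\cap\{s\ge\eps\},\ \dot D_\sigma\cap\{s=\eps\}).
\end{equation}

{\em Step 2: their spines.} Let $A$ be the piece containing $\hat\sigma$, and let $k=\dim\sigma$. The germ of $Y$ at $\hat\sigma$ is isomorphic both to $\R^k\times D_\sigma$ and to $\R^d\times N_A$. By Lemma \ref{cancel} and (R1),
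$$\dot D_\sigma\sm Z\cong\R^{d-k}\times F(N_A).$$
By Lemma \ref{ends}(i), this space has a spine isomorphic to $K_A$; let $\phi$ be a corresponding function. By (\ref{block}) and Lemma \ref{ends}(ii), for small $\eps$ we may identify $(L_\sigma,\partial L_\sigma)$ with $(\{\phi\le1\},\{\phi=1\})$. We obtain a copy $K_\sigma\subset L_\sigma$ of $K_A$, and embeddings $m_c:L_\sigma\to L_\sigma$ for $0<c\le1$. Put
$$Q_\sigma=(L_\sigma\times\{1\})\cup(\partial L_\sigma\times[0,1]).$$
By (\ref{polar}), the map $(x,u;c)\mapsto(m_c(x),cu)$ is an isomorphism of $Q_\sigma\times(0,1]$ onto the complement of $K_\sigma\times\{0\}$ in $L_\sigma\times[0,1]$.

{\em Step 3: coning.} By descending induction on $\sigma\subset Z$, we construct continuous definable maps $\Phi_\sigma:L_\sigma\times[0,1]\to E_\sigma$ with the following properties.

(a) $\Phi_\sigma$ extends $\Phi_\tau$ for $\sigma<\tau\subset Z$, and it maps $(L_\sigma\sm\partial L_\sigma)\times[0,1]$ into $E_\sigma\sm\partial E_\sigma$.

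(b) $\Phi_\sigma$ satisfies (i), and gives a label preserving bijection $L_\sigma\times(0,1]\to E_\sigma\sm Z$.

(c) $\Phi_\sigma$ satisfies (iii) over $E_\sigma\cap Z$.

The maps $\Phi_\tau$ with $\tau>\sigma$ agree on overlaps, because a point of $L_\tau\cap L_{\tau'}$ lies in $L_\upsilon$ for some $\upsilon\ge\tau,\tau'$. Together with the identity on $L_\sigma\times\{1\}$, they define a map
$$\Phi':Q_\sigma\to L_\sigma\cup\partial E_\sigma.$$
By (a)--(c) for the $\Phi_\tau$, it is bijective over the complement of $Z$, and its fibers over $Z$ are as in (iii). Define
$$\Phi_\sigma(m_c(x),cu)=c\cdot\Phi'(x,u),\qquad\Phi_\sigma|_{K_\sigma\times\{0\}}=\hat\sigma,$$
for $(x,u)\in Q_\sigma$ and $0<c\le1$. This is continuous, since $c\to0$ on approaching $K_\sigma\times\{0\}$. Properties (a) and (b) follow from the cone structure of $E_\sigma$ described in Step 1. The fiber over $\hat\sigma$ is $K_\sigma$. Any other point of $E_\sigma\cap Z$ is uniquely of the form $c\cdot z$ with $z\in\partial E_\sigma\cap Z$. It lies in the same piece as $z$, and its fiber is the image under $m_c$ of the fiber over $z$. This proves (c).

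The maps $\Phi_\sigma$ assemble in the same way to a map $\Phi$ satisfying (i) and (iii). On $L\times(0,1]$ it is a proper continuous bijection onto $s^{-1}(0,\eps]$, which gives (ii).
\end{pf}

\subsection{Passing a Critical Level}

\begin{lemma}\label{morse}
Let $\rho:U\to[0,1)$ be a proper continuous definable function on a space, and let $0<c<1$. Suppose that $\rho$ is definably trivial, compatibly with the pieces, near each point of $Z=\rho^{-1}(c)$ outside a finite set $\Gamma\subset Z$. Let $K$ be a spine of $\{\rho<c\}$. For $p\in\Gamma$, let $P_p$ be a spine of the open link of $(\{\rho\le c\},Z)$ at $p$. Then, for small $\eps>0$, the space $\{\rho<c+2\eps\}$ has a spine which is, as a set, the disjoint union of $\Gamma$, a copy of $K$, and copies of the $P_p\times(0,1)$.
\end{lemma}

\begin{pf}
Repartition $Z$ into the open simplices of a triangulation having the points of $\Gamma$ among its vertices. Apply Proposition \ref{prescribe} on each side of $Z$, with $s=|\rho-c|$. Outside $\Gamma$, use the one-point spines of (R2). At $p\in\Gamma$, use $P_p$ on the lower side and any spine on the upper side. We get maps $\Phi^\pm$ and $r^\pm:L^\pm\to Z$, where $L^\pm=\rho^{-1}(c\pm\eps)$. Put $P^\pm=(r^\pm)^{-1}(\Gamma)$. Then $P^-\cong\coprod P_p$, and the maps $r^\pm$ give isomorphisms, for the original labels,
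\begin{equation}\label{match}
L^-\sm P^-\cong Z\sm\Gamma\cong L^+\sm P^+.
\end{equation}

By Lemma \ref{ends}(ii), after replacing $K$ by a copy, the space $\{\rho\le c-\eps\}\sm K$ is a half-open collar of $L^-$. Concatenating this collar with $\Phi^-$ gives a proper map
$$\Theta:L^-\times(-1,0]\to\{\rho\le c\}\sm K.$$
It is an isomorphism over $\{\rho<c\}\sm K$, and $\Theta(\cdot,0)=r^-$. Thus the set
$$K'=K\cup\Theta(P^-\times(-1,0))\cup\Gamma$$
is compact. Gluing $\Theta$ to $\Phi^+$ by (\ref{match}) identifies $\{\rho\le c+\eps\}\sm K'$ with
$$E=(L^+\times[-1,1])\sm J,\qquad J=(L^+\times\{-1\})\cup(P^+\times[-1,0]).$$

The compact set $J$ is stable under lowering the second coordinate. Therefore $h(x,u)=(1+u)\,\mathrm{dist}((x,u),J)$ is strictly increasing in $u$ on each vertical segment of $E$, and tends to $0$ at its lower end. With $\phi(x,u)=h(x,u)/h(x,1)$, the map $(x,\phi):E\to L^+\times(0,1]$ is an isomorphism. The sets $\{\phi\ge a\}$, $a>0$, are compact, so $\phi$ extends continuously by zero to $K'$. Finally, extend $\phi$ over $\{c+\eps\le\rho<c+2\eps\}$, which is isomorphic to $L^+\times[1,\infty)$ by Hardt's theorem. This exhibits $K'$ as a spine.
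\end{pf}

\subsection{Spines of Milnor Fibers}

We prove Theorem \ref{milnor} by induction on $\dim_\C V$. As in \cite{Le2} and \cite{LM}, we use a pencil of hyperplane sections. As in \cite{Gr3}, the descending set of each critical point is the cone on a spine found at the previous stage. If $\dim_\C V=0$, the Milnor fiber is empty.

Let $V\subset\C^m$. Refining the partition only strengthens the claim. So we may assume that it is a Whitney stratification in which $\{0\}$ and $V_0$ are unions of strata, where $V_t=f^{-1}(t)$. By Sard's theorem, there is a linear form $\ell$ whose kernel $H$ is transverse to all strata other than $\{0\}$.

{\em Step 1: choice of radii.} Near $0$, the function $|x|$ has no critical points on the strata of $(V_0\cap H)\sm\{0\}$. Hence the stratified critical set of $(\ell,|x|)$ on $V_0\sm\{0\}$, which is relatively closed by Whitney's condition (a), misses $H$. By the \L ojasiewicz inequality, for $k$ large, $\delta$ small, and $\eta=\delta^k$, it misses the compact set
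$$R=\{\delta/2\le|x|\le\delta,\ |\ell|\le\eta\}.$$
By $a_f$, the map $(\ell,|x|)$ is also a stratified submersion on $V_t$ at all points of $R$, for small $t>0$. Lemma \ref{tube}, applied to $\max(|x|,|\ell|^{1/k})$, identifies the Milnor fiber with
$$U=V_t\cap\{|x|<\delta,\ |\ell|<\eta\}.$$

Let $\Gamma$ be the stratified critical set of $\ell$ on $U$. It lies in $\{|x|<\delta/2\}$. It misses $H$, because $f$ is submersive on the strata of $(V\cap H)\sm V_0$ near $0$. It is also finite. Indeed, it is definable, and $\ell$ is constant on the components of its intersection with each stratum, so $\ell(\Gamma)$ is finite. The set $\Gamma$ is closed and analytically constructible in $U$, hence analytic. Each fiber of $\ell|_\Gamma$ is thus a compact analytic subset of a ball, and so is finite.

{\em Step 2: an exhaustion.} Define a proper function $\rho:U\to[0,1)$ by
$$\rho=\max(a,b),\qquad a=|\ell|/\eta,\qquad b=2|x|/\delta-1.$$
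Near a point outside $\Gamma$ at which $\rho>0$, either $\rho=a$ is a stratified submersion, or $\rho=b$ is one, or $(a,b)$ is one. In each case $\rho$ is locally trivial, by Theorem \ref{isotopy}. In the last case we use the coordinates $(\max(a,b),\,a-b)$ on $\R^2$.

For small $c>0$, Theorem \ref{isotopy} applied to $\ell$ shows that $\{\rho<c\}$ is the product of an open disc with the Milnor fiber of $f|_{V\cap H}$. By induction and Lemma \ref{ends}(i), it has a spine meeting each stratum $B$ in dimension at most $\dim_\C B-2$.

{\em Step 3: the critical points.} Let $p\in\Gamma$ and $v=\ell(p)\ne0$. Consider the holomorphic germ $g=(v-\ell)/(v+\ell)$ on $(V_t,p)$. Near $p$, the function $\rho(p)-\rho$ has the same sign as $\mathrm{Re}\,g$. By Lemma \ref{tube}, the open link at $p$ which occurs in Lemma \ref{morse} is
$$V_t\cap\{|x-p|<\gamma,\ |\mathrm{Im}\,g|<\gamma^{j},\ \mathrm{Re}\,g=t'\},\qquad0<t'\ll\gamma\ll1,$$
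for any fixed $j\ge1$. For large $j$, this is the part of the Milnor--L\^e fibration of $g$ lying over an open segment. It is therefore the product of $\R$ with the Milnor fiber of $g$. Since $\dim_\C V_t<\dim_\C V$, it has a spine $P_p$ with $\dim_\R P_p\cap B\le\dim_\C B-2$.

By Hardt's theorem, $\rho$ is trivial over the intervals complementary to a finite set of levels, which we take to include $\rho(\Gamma)$. The isomorphism class of $\{\rho<c\}$ can change only when $c$ passes one of these levels. Apply Lemma \ref{morse} at each positive one in turn. The sets added to the spine are copies of $P_p\times(0,1)$ and points of $\Gamma$. They meet $B$ in dimension at most $\dim_\C B-1$; for the points, note that a stratum meeting $V_t$ has positive dimension. This proves Theorem \ref{milnor}. \hfill$\Box$

\subsection{The Collapse along a Ray}

We return to the setting of Section 1.1, and work near $X_0$, where $f$ is submersive on the strata $B$. Put
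$$v(\theta)=\left(\frac{1+i\theta}{1-i\theta}\right)^4,\qquad\tilde f(x,\theta)=f(x)/v(\theta),\qquad\theta\in\C\sm\{\pm i\}.$$
As $\theta$ runs over $[0,1]$, the point $v(\theta)$ goes once around the unit circle. For small $\eps_0>0$, let
$$\tilde Y=\{(x,\theta)\mid\theta\in\R,\ x\in X_{s\,v(\theta)}\mbox{ for some }0\le s<\eps_0\}.$$
Partition $\tilde Y$ according to the stratum containing $x$, and according to whether $x$ lies over $\partial\Omega$.

\begin{lemma}\label{whitney}
The stratification $\cS$ induces a Whitney stratification of $f^{-1}[0,\infty)$ near $f^{-1}(0)$. The above partition of $\tilde Y$ is a Whitney stratification, and $(\tilde f,\theta):\tilde Y\to[0,\eps_0)\times\R$ is a proper Thom map.
\end{lemma}

\begin{pf}
Apply Theorem \ref{wf} to $\tilde f$ and the product stratification of $X\times(\C\sm\{\pm i\})$. Intersect the strata with $\tilde f^{-1}[0,\infty)$. The tangent spaces to the new strata with $\tilde f>0$ contain the tangent spaces to the fibers of $\tilde f$. So $w_{\tilde f}$ implies Verdier's condition (w) for these strata over the strata with $\tilde f=0$. For subanalytic strata, (w) implies Whitney's conditions \cite{Ve}. Between two strata with $\tilde f>0$, Whitney's conditions hold by transversality.

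The function $\theta$ is submersive on all these strata. We may therefore cut with $\theta=0$, which gives the first claim, or with $\theta\in\R$. By $a_f$, the boundary of $\Omega$ is transverse to the strata of all the nearby fibers, so we may also cut with $\Omega$. The kernels of $d(\tilde f,\theta)$ on the strata of $\tilde Y$ are the tangent spaces to the strata of the $X_t$. Thom's condition thus follows from $a_f$, Whitney's condition (a), and transversality.
\end{pf}

Let $z\in A$ and $a=\dim_\C A$. Choose a holomorphic map to $\C^a$, defined near $z$, which restricts to a coordinate system on $A$ centered at $z$. By local triviality, the germ of $f^{-1}[0,\infty)$ at $z$ is $\R^{2a}\times N_A$, where $N_A$ is its intersection with the complex normal slice. By Lemma \ref{cancel}, the isomorphism class of $N_A$ is independent of the choices. It is locally constant along $A$, hence constant. By Lemma \ref{tube}, we have $F(N_A)\cong F_A$.

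Now let $Y=\bigcup_{0\le t\le\eps_0/2}X_t$, $Z=X_0$, and $s=f$. Split each $A\cap X_0$ into its parts over the interior and over the boundary of $\Omega$. Along the first part, the model is $N_A$. At a point of the second part, trivialize over $\R^{2a}$ using a real analytic map whose first component defines $\Omega$. By Lemma \ref{cancel} its fiber is again $N_A$, so the model is $[0,\infty)\times N_A$. By (R1) and Lemma \ref{ends}(i), any spine $K_A$ of $F_A$ gives an isomorphic spine of the open link of this model.

Proposition \ref{prescribe} therefore gives an $\eps_1>0$ and a continuous definable family of maps
$$\Phi_s:X_{\eps_1}\to X_s,\qquad0\le s\le\eps_1.$$
They are isomorphisms for $s>0$, and all fibers of $\Phi_0$ over $A\cap X_0$ are isomorphic to $K_A$.

\subsection{The Collapse over the Disc}

\begin{pf}[Proof of Theorem \ref{realize}]
Apply Theorem \ref{isotopy}(ii) to the Thom map of Lemma \ref{whitney}, over the line of $\theta$. We obtain stratum preserving homeomorphisms $T_\theta$ from the fiber of $\tilde Y$ over $0$ to its fiber over $\theta$, and homeomorphisms $\lambda_\theta$ of $[0,\eps_0)$. They are continuous and definable in $\theta$, and $T_\theta(X_s)=X_{\lambda_\theta(s)v(\theta)}$. For small $\eps>0$, define
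$$\Psi^\theta_s=T_\theta\circ\Phi_{\lambda_\theta^{-1}(s)}:X_{\eps_1}\to X_{s\,v(\theta)},\qquad0\le\theta\le1,\quad0\le s\le\eps.$$
These maps are isomorphisms for $s>0$. Since $T_\theta$ preserves each $A$, the maps $\Psi^\theta_0$ have the required fibers.

It remains to reconcile the two families $\Psi^0$ and $\Psi^1$, which lie over the same ray. For $s>0$, let $h_s=(\Psi^1_s)^{-1}\circ\Psi^0_s$, an automorphism of $X_{\eps_1}$. Put $m=\max(s,(1-\theta)\eps)$, and define
$$\Xi^\theta_s=\Psi^\theta_s\circ h_m\quad\mbox{for }(\theta,s)\ne(1,0),\qquad\Xi^1_0=\Psi^0_0.$$
Continuity is in question only at $(\theta,s)=(1,0)$. The uniform distance between maps is unchanged by composing on the right with a bijection, so
$$\|\Xi^\theta_s-\Psi^0_m\|=\|\Psi^\theta_s\circ h_m-\Psi^1_m\circ h_m\|=\|\Psi^\theta_s-\Psi^1_m\|.$$
As $(\theta,s)\to(1,0)$, we have $m\to0$. The right-hand side then tends to $0$, and $\Psi^0_m\to\Psi^0_0$ uniformly. Hence $\Xi$ is continuous.

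For $x\in X_{\eps v(\theta)}$, set
$$\Phi(x,u)=\Xi^\theta_{\eps u}\bigl((\Xi^\theta_\eps)^{-1}(x)\bigr).$$
We have $\Xi^1_s=\Psi^0_s$ and $\Xi^0_s=\Psi^0_s\circ h_\eps$, so the formulas for $\theta=0$ and $\theta=1$ agree. Thus $\Phi$ is a collapse of $f$. Each collapsing map is an isomorphism followed by one of the maps $\Psi^\theta_0$, and so has the required fibers.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main}]
A complex normal slice to $A$ meets $B$ in complex dimension $\dim_\C B-\dim_\C A$, or not at all. Choose each $K_A$ by applying Theorem \ref{milnor} to such a slice, and apply Theorem \ref{realize}.
\end{pf}

\subsection{Identification of the Fibers, and the Corollaries}

\begin{pf}[Proof of Proposition \ref{nearby}]
By the Milnor--L\^e fibration theorem, rotating $f$ does not change the isomorphism classes of the Milnor fibers or of $\psi_fP$. So we may assume $t=\eps$. Let $Y=\bigcup_{0\le s\le\eps}X_s$.

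(i) Define $\rho$ on $Y$ by $\rho(\Phi(x,u))=\max(|r_t(x)-z|,u)$, and by $\rho(y)=|y-z|$ for $y\in X_0$. It is continuous, because $Y$ is a quotient of the compact set $(X_t\times[0,1])\sqcup X_0$, and it vanishes only at $z$. By Lemma \ref{tube}, the Milnor fiber is isomorphic to $\{\rho<\delta,\ f=t'\}$ for $0<t'\ll\delta\ll1$. The map $\Phi$ identifies this set with $\{x\in X_t\mid|r_t(x)-z|<\delta\}$. Hardt's theorem, applied to $|r_t(x)-z|$, shows that $r_t^{-1}(z)$ is a spine.

(ii) Let $j:Y\sm X_0\to Y$ be the inclusion. Restriction to the positive ray gives a morphism $\psi_fP\to(Rj_*j^*P)|_{X_0}$. It is an isomorphism, since the stalks of both sides compute the cohomology of the Milnor fiber. The pullback of $j^*P$ to $X_t\times(0,1]$ has cohomology sheaves which are locally constant along the intervals. So it is the pullback of $P|_{X_t}$ \cite[Proposition 2.7.8]{KS}, and the same is true of its direct image on $X_t\times[0,1]$. Now apply proper base change to $\Phi:X_t\times[0,1]\to Y$.
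\end{pf}

\begin{pf}[Proof of Corollary \ref{thomle}]
Suppose that $A$ contains a point $z\in X_0\sm\Sigma$, and let $S$ be the stratum of $\cS_0$ through $z$. Near $z$, the function $f$ is trivial relative to $\cS_0$. Hence $f^{-1}[0,\infty)$ is locally $f^{-1}(0)\times[0,\infty)$. By Lemma \ref{cancel} and (R2), the space $F_A$ has a one-point spine, lying in $S\sm f^{-1}(0)$. This spine satisfies the dimension bound, since $\dim_\C A<\dim_\C S$.

Use these spines for all such $A$, and those of Theorem \ref{milnor} for the remaining strata. Then $r_t$ is proper and bijective over $X_0\sm\Sigma$, so it is a homeomorphism there. If $\Sigma\cap A$ has complex dimension $e$, its preimage has real dimension at most $2e+\dim_\C X_t-\dim_\C A\le\dim_\C X_t+e$.
\end{pf}

\begin{pf}[Proof of Corollary \ref{affine}]
(i) Embed $U$ as a closed subvariety of $\C^m$. Let $V\subset\C^m\times\C$ be the closure of $\{(tu,t)\mid u\in U,\ t\ne0\}$, partitioned into $V\cap\{t=0\}$ and the images of the sets $B\times\C^*$. The Milnor fiber of $t$ at the origin is the intersection of $U$ with a large open ball. By Hardt's theorem it is isomorphic to $U$. So Theorem \ref{milnor} provides $K$.

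Apply Proposition \ref{prescribe} to the pair $(\{\phi\le1\},K)$, with $K$ partitioned into open simplices and with arbitrary spines. It presents $\{\phi\le\eps\}$ as a mapping cylinder over $K$ whose lines stay in the strata. Together with the collar $\{\phi\ge\eps\}$, this gives the retraction.

(ii) Embed $Z$ in $\PP^n$. Since $U\to\PP^n$ is affine, $U$ embeds as a closed subvariety of the total space $M$ of a vector bundle on $\PP^n$. Let $X\subset M\times\C$ be the closure of $\{(tu,t)\mid u\in U,\ t\ne0\}$. Its intersection $Z'$ with the zero section of $M\times\C\to\PP^n$ is the closure of $g(U)$. Choose an algebraic Whitney stratification $\cS$ compatible with $f^{-1}(0)$, with $Z'$, and with the images of the sets $B\times\C^*$. Let $\Omega$ be a disc bundle of generic radius, for a real algebraic Hermitian metric.

Apply Theorem \ref{main}, and identify $X_\eps$ with a subset of $U$ by dividing by $\eps$. Put $K=r_\eps^{-1}(Z')$ and $r=r_\eps|_K$, and extend the stratification of $Z'$ to a partition of $Z$ into smooth subvarieties. The dimension bound is that of Theorem \ref{main}.

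Let $\hat P$ be the pullback of $P$ to $X\sm f^{-1}(0)\cong U\times\C^*$, extended by zero. Let $j:U\times(0,\infty)\to M\times\R$ be the map $(u,t)\mapsto(tu,t)$. The complex $Rj_*j^*\hat P$ is conic on the real vector bundle $M\times\R\to\PP^n$. Its restriction to the zero section is therefore its direct image on $\PP^n$ \cite[Proposition 3.7.5]{KS}, which is $Rg_*P$. On the other hand, this restriction is supported on $Z'$, where it equals $\psi_f\hat P|_{Z'}$. By Proposition \ref{nearby} and proper base change, that is $Rr_*(P|_K)$.
\end{pf}

\begin{thebibliography}{BMM}

\bibitem[AC]{AC} N. A'Campo, {\em Sur la monodromie des singularit\'es isol\'ees d'hypersurfaces complexes}, Invent. Math. 20 (1973).

\bibitem[BMM]{BMM} J. Brian\c con, Ph. Maisonobe, M. Merle, {\em Localisation de syst\`emes diff\'erentiels, stratifications de Whitney et condition de Thom}, Invent. Math. 117 (1994).

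\bibitem[CM]{CM} C.-H. Cho, G. Marelli, {\em Gradient-like vector fields on a complex analytic variety}, arXiv:0908.1862.

\bibitem[Cl]{Cl} C. H. Clemens, {\em Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977).

\bibitem[Co]{Co} M. M. Cohen, {\em Simplicial structures and transverse cellularity}, Ann. of Math. 85 (1967).

\bibitem[DM]{DM} L. van den Dries, C. Miller, {\em Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[Du]{Du} A. Durfee, {\em Neighborhoods of algebraic sets}, Trans. Amer. Math. Soc. 276 (1983).

\bibitem[GM1]{GM1} M. Goresky, R. MacPherson, {\em Morse theory and intersection homology theory}, Ast\'erisque 101--102 (1983).

\bibitem[GM2]{GM2} M. Goresky, R. MacPherson, {\em Stratified Morse Theory}, Springer, 1988.

\bibitem[Gr1]{Gr1} M. Grinberg, {\em A generalization of Springer theory using nearby cycles}, Represent. Theory 2 (1998).

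\bibitem[Gr2]{Gr2} M. Grinberg, {\em Gradient-like flows and self-indexing in stratified Morse theory}, Topology 44 (2005).

\bibitem[Gr3]{Gr3} M. Grinberg, {\em Dimensions of the ascending and descending sets in complex stratified Morse theory}, arXiv preprint, 2010.

\bibitem[HM]{HM} H. Hamm, N. Mihalache, {\em Deformation retracts of Stein spaces}, Math. Ann. 308 (1997).

\bibitem[HK]{HK} M. Harada, K. Kaveh, {\em Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, {\em Sheaves on Manifolds}, Springer, 1990.

\bibitem[Ke]{Ke} D. Kerner, {\em Andreotti-Frankel-Hamm theorem for morphisms of algebraic varieties}, arXiv:2505.01906.

\bibitem[L1]{Le1} L\^e D. T., {\em Some remarks on relative monodromy}, in: Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[L2]{Le2} L\^e D. T., {\em Poly\`edres \'evanescents et effondrements}, in: A F\^ete of Topology, Academic Press, 1988.

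\bibitem[LM]{LM} L\^e D. T., A. Menegon Neto, {\em Vanishing polyhedron and collapsing map}, Math. Z. 286 (2017); arXiv:1511.06812.

\bibitem[Me]{Me} A. Menegon Neto, {\em L\^e's polyhedron for line singularities}, arXiv:1202.0985.

\bibitem[Pa]{Pa} A. Parusi\'nski, {\em Limits of tangent spaces to fibres and the $w_f$ condition}, Duke Math. J. 72 (1993).

\bibitem[PS]{PS} P. Portilla Cuadrado, B. Sigur{\dj}sson, {\em The total spine of the Milnor fibration of a plane curve singularity}, arXiv:2305.12555.

\bibitem[S1]{Sh1} M. Shiota, {\em Geometry of Subanalytic and Semialgebraic Sets}, Progress in Math. 150, Birkh\"auser, 1997.

\bibitem[S2]{Sh2} M. Shiota, {\em PL and differential topology in o-minimal structure}, arXiv:1002.1508.

\bibitem[Ve]{Ve} J.-L. Verdier, {\em Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\end{thebibliography}

\end{document}
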